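\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\ATR}{\mathsf{ATR}_0}
\newcommand{\PCA}{\Pi^1_1\text{-}\mathsf{CA}_0}
\newcommand{\PCAG}{\Pi^1_1\text{-}\mathsf{CA}^{\Gamma}}
\newcommand{\FRA}{\mathsf{FRA}}
\newcommand{\LWP}{\mathsf{LWP}}
\newcommand{\QWP}{\mathsf{QWP}}
\newcommand{\TLPP}{\mathsf{TLPP}}
\newcommand{\TR}{\mathsf{TR}}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\KB}{\operatorname{KB}}
\newcommand{\HJ}{\operatorname{HJ}}
\newcommand{\uhr}{\upharpoonright}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The shift graph and Fra\"iss\'e's conjecture]{Borel colorings of the shift graph and the exact strength of Fra\"iss\'e's conjecture}
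\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the reverse mathematics strength of Fra\"iss\'e's conjecture $\FRA$, and of the theorem that the shift graph has no finite Borel coloring. The following hold over $\ACA$.
\begin{enumerate}
\item $\FRA$ is equivalent to the statement that for every linear order $L$ and well-order $\alpha$, there is an $\omega$-model in which $L$ has a well-founded part $I$ and the Turing jump can be iterated along $I\cdot\alpha$.
\item $\FRA$ lies strictly between Towsner's transfinite leftmost path principle and Freund's pseudo $\Pi^1_1$-comprehension, the best upper bound previously known.
\item The shift graph has no completely determined Borel $3$-coloring if and only if, for every well-order $\alpha$, every set belongs to an $\omega$-model in which its $\alpha$th hyperjump exists. In particular, $\PCA$ does not prove that the shift graph has infinite Borel chromatic number.
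\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

A Borel code is \emph{completely determined} if membership in it can be evaluated at every point. Working with such codes, as proposed in \cite{ADMSW}, one can ask how strong a theorem about Borel sets is without having $\ATR$ built into its statement. Category and measure turn out to need little strength.

\begin{theorem}[\cite{ADMSW,Westrick}]
The statements that every completely determined Borel set has the property of Baire, and that every completely determined Borel set is measurable, are each strictly weaker than $\ATR$.
\end{theorem}

A third regularity property of Borel sets is the Ramsey property \cite{GP}. Its basic application in Borel combinatorics is to the \emph{shift graph}, which joins each infinite $X\subseteq\N$ to $X\setminus\{\min X\}$. This graph has no Borel coloring with finitely many colors \cite{KST}. In this paper we find the strength of that theorem. The most interesting case is that of $\Delta^0_2$ colorings, where the question meets a long-standing problem of reverse mathematics.

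Fra\"iss\'e's conjecture $\FRA$, proved by Laver \cite{Laver}, says that in any infinite sequence of countable linear orders, some term embeds in a later one. Shore \cite{Shore} showed that $\FRA$ implies $\ATR$, and Chopra \cite{Chopra} recently showed that the converse fails. Montalb\'an proved $\FRA$ in $\PCA$ by way of the following theorem, whose hypothesis is also known as ``$3$ is $\Delta^0_2$-bqo.''

\begin{theorem}[\cite{Montalban17}]\label{thm:montalban}
$\ATR$ proves that if the shift graph has no $\Delta^0_2$ $3$-coloring, then $\FRA$ holds.
\end{theorem}

Since $\FRA$ is $\Pi^1_2$, it cannot be equivalent to $\PCA$. The natural candidates are the $\Pi^1_2$ approximations to $\PCA$ studied by Towsner \cite{Towsner} and by Suzuki and Yokoyama \cite{SY}. Roughly, the first of these assert that a hyperjump exists in some $\omega$-model, and they differ in how many Turing jumps of it the model must contain. Towsner's principle $\TLPP$ provides $\alpha$ jumps, for a well-order $\alpha$ given in advance. Freund's principle $\PCAG$ asks for a model of $\ATR$. Freund \cite{Freund24} derived $\FRA$ from $\PCAG$, and this has been the best upper bound; see also \cite{FKM}.

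We show that the number of jumps required lies between these two. It is linear in the model's version of $\omega_1^{ck}$. Call an initial segment $I$ of a linear order $L$ its \emph{well-founded part} if $I$ is well-ordered and $L\setminus I$ has no least element.

\begin{definition}
The \emph{linear well-founded part principle} $\LWP$ is the following statement. For every set $Z$, linear order $L$ and well-order $\alpha$, there is a coded $\omega$-model of $\ACA$ which contains $Z$, $L$ and $\alpha$ and satisfies: ``$L$ has a well-founded part $I$, and there is a jump hierarchy over $Z\oplus L\oplus\alpha\oplus I$ along $I\cdot\alpha$.''
\end{definition}

Our main results are the following three theorems.

\begin{theorem}\label{thm:main}
The following are equivalent over $\ACA$.
\begin{enumerate}
\item $\FRA$.
\item $\LWP$.
\item The shift graph has no $\Delta^0_2$ $3$-coloring.
\item Every $\Delta^0_2$ function from $[\N]^\omega$ to a finite set is constant on the cofinite subsets of some infinite set.
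\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:strict}
Over $\ACA$, $\FRA$ implies that every set belongs to an $\omega$-model of $\ACA+\TLPP$, and $\PCAG$ implies that every set belongs to an $\omega$-model of $\ACA+\FRA$. Thus $\FRA$ lies strictly between $\TLPP$ and $\PCAG$, both in implication and in consistency strength.
\end{theorem}

\begin{theorem}\label{thm:borel}
The following are equivalent over $\ACA$.
\begin{enumerate}
\item The shift graph has no completely determined Borel $3$-coloring.
\item It has no completely determined Borel coloring with finitely many colors.
\item For every set $Z$ and well-order $\alpha$, some coded $\omega$-model of $\ACA$ contains $Z$ and $\alpha$ and satisfies: ``there is a hyperjump hierarchy over $Z\oplus\alpha$ along $\alpha$.''
\end{enumerate}
\end{theorem}

The product $I\cdot\alpha$ has a simple origin. A $\Delta^0_2$ coloring changes its mind along a well-order $\alpha$. Between two changes one must wait for an open event, and the wait has rank below $\omega_1^{ck}$. We will see that replacing $I\cdot\alpha$ by $I\cdot I$ already gives a strictly stronger principle. We do not compute the proof-theoretic ordinal of $\FRA$.

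Several ingredients come from earlier work. Approximating jumps and hyperjumps by means of a fast-growing set is the standard way to reverse Ramsey theorems \cite[Sections V.9 and VI.6]{sosa}. Freund \cite{Freund23} showed that colorings of the shift graph with three colors already have strength, and \cite{FMPS} did the same for a point beside a two-element chain. Coloring by a first difference goes back to Cole and Vishkin \cite{CV}. The orders in Section \ref{sec:shift} are modeled on Montalb\'an's signed trees \cite{Montalban06}. Our upper bound follows the outline of Freund's \cite{Freund24}, where statement (4) of Theorem \ref{thm:main} was introduced for two colors. To count the jumps, we combine it with a form of the Gandy basis theorem and a recursion like Avigad's \cite{Avigad}. The upper bound in Theorem \ref{thm:borel} is a local version of the proof of the Galvin--Prikry theorem by $\Pi^1_1$ transfinite recursion \cite{Tanaka}.

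\section{Notation and Preliminaries}

Our reference for second-order arithmetic is \cite{sosa}. The base theory is $\ACA$. It provides K\"onig's lemma, arithmetical transfinite induction, effective transfinite recursion, and the arithmetic of well-orders, including exponentiation \cite{Hirst}.

For $X\in[\N]^\omega$, we list its elements as $x_0<x_1<\cdots$ and call the sets $X_m=\{x_m,x_{m+1},\dots\}$ its \emph{tails}. For finite sets, $s\sqsubseteq t$ means that $s$ is an initial segment of $t$, and $t^-$ is $t$ without its least element. We write $X\subseteq^*Y$ if $X\setminus Y$ is finite. The pairing function $\langle i,j\rangle$ is a polynomial, increasing in each argument.

The product $K\cdot J$ is the sum of $J$ many copies of $K$, and $K^*$ is the reverse of $K$. In the Kleene--Brouwer order $\KB(T)$ of a tree, $\sigma<\tau$ if $\sigma$ properly extends $\tau$ or lies to its left. Every linear order $\alpha$ on a subset of $\N$ embeds in the Kleene--Brouwer order of the tree of its descending sequences. To define the image of $a$, run through the numbers $n\leq a$ with $n\geq_\alpha a$, and record those which are $\alpha$-smaller than all earlier ones.

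We take $A'=\{\langle i,n\rangle:\Phi_i^A(n)\text{ halts}\}$. A computation with $s$ steps queries only numbers below $s$. A \emph{jump hierarchy} over $A$ along $J$ is a set $H\subseteq J\times\N$ whose columns satisfy $H_\lambda=(A\oplus H_{<\lambda})'$. We use the following standard fact.

\begin{lemma}[$\ACA$]\label{lem:recursion}
Suppose there is a jump hierarchy over $A$ along a well-order $J$. Suppose that a linear order $K$ and an embedding of $\omega\cdot(1+K)$ into $J$ are arithmetical in $A$. Then every arithmetical transfinite recursion along $K$, with parameters arithmetical in $A$, has a solution.
\end{lemma}
\begin{proof}
Finitely many jumps of $A$ compute $K$, the embedding and the parameters. These jumps are supplied by the first copy of $\omega$. Each step of the recursion takes a fixed finite number of jumps, which are supplied by the copy of $\omega$ attached to that step. So effective transfinite recursion gives indices that compute each stage of the solution from the corresponding level of the hierarchy.
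\end{proof}

Let $T_e^A$ be the tree of all $\sigma$ such that $\Phi_e^A$ rejects no initial segment of $\sigma$ within $|\sigma|$ steps. Every $A$-computable tree is contained in some $T^A_e$ with the same paths. The \emph{hyperjump} of $A$ is
$$\HJ(A)=\{\langle e,\sigma\rangle: T_e^A\text{ has no path extending }\sigma\}.$$
Hyperjump hierarchies are defined in the same way as jump hierarchies.

Every coded $\beta$-model satisfies $\ATR$ \cite[Theorem VII.2.7]{sosa}. Also, $\ATR$ proves the open Ramsey theorem \cite[Lemma V.9.4]{sosa}: if $U$ is open, then every infinite set has an infinite subset $Y$ which is \emph{homogeneous}, meaning that all or none of the infinite subsets of $Y$ belong to $U$. Both alternatives are $\Pi^1_1$, so they are absolute for $\beta$-models.

A \emph{Borel code} is a well-founded tree with clopen sets at its leaves and with every other node marked as a union or an intersection. An \emph{evaluation map} for $X$ assigns $0$ or $1$ to each node, in agreement with $X$ at the leaves and with the marks elsewhere. It is unique if it exists, and the code is completely determined if it exists for all $X$. Under $\ATR$, all codes are completely determined and all $\Delta^1_1$ sets have codes \cite[Section V.3]{sosa}.

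\section{The shift graph in reverse mathematics}\label{sec:shift}

A function on $[\N]^\omega$, possibly with number arguments, is $\Delta^0_2$ if for some set $P$ its value at $X$ is computed from $(P\oplus X)'$ by a single procedure which halts for every $X$. A function $f$ on $[\N]^{<\omega}$ is \emph{eventually constant} if for every $X$ it takes a single value $\bar f(X)$ on all long enough initial segments of $X$. Every $\Delta^0_2$ function on $[\N]^\omega$ has the form $\bar f$, provably in $\ACA$ \cite[Lemma 3.1]{Montalban17}.

A \emph{change} of an eventually constant $f$ is a finite set $s$ such that $s=\emptyset$ or $f(s)\neq f(s\setminus\{\max s\})$. For a change $s$, let $\rho(s)$ be the sequence of all nonempty changes $s'\sqsubseteq s$. These sequences form a well-founded tree, whose Kleene--Brouwer order we call $\delta_f$. So $\delta_f$ is a well-order, $\rho$ is injective, and
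$$s\sqsubset s'\implies\rho(s')<\rho(s).$$

Throughout, $\cC$ is either the class of $\Delta^0_2$ functions or the class of Borel functions. In the second case we assume $\ATR$. Both of our lower bounds pass through the following principle.

\begin{definition}
Let $\TR(\cC)$ be the statement that every $a:[\N]^\omega\to2$ in $\cC$ is constant on the tails of some infinite set.
\end{definition}

\begin{proposition}[$\ACA$]\label{prop:three}
If the shift graph has no $3$-coloring in $\cC$, then $\TR(\cC)$ holds.
\end{proposition}
\begin{proof}
Suppose $a$ is a counterexample to $\TR(\cC)$. Then every $X$ has infinitely many tails of each color, so there is a least $d=d(X)$ with $a(X_d)=1$ and $a(X_{d+1})=0$. Either $d(X)=d(X_1)+1$, or $d(X)=0$ and $d(X_1)>0$. Give $X$ the color $0$ if $d(X)=0$, the color $1$ if $d(X)$ is odd, and the color $2$ otherwise. This is a $3$-coloring in $\cC$.
\end{proof}

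The same function $d$ can be turned into a counterexample to $\FRA$. We represent its positive values by rapidly increasing ordinals, and the value $0$ by a reversed ordinal.

\begin{proposition}[$\ACA$]\label{prop:fra}
$\FRA$ implies $\TR(\Delta^0_2)$.
\end{proposition}
\begin{proof}
Suppose that $f$ is eventually constant and $\bar f$ is a counterexample to $\TR(\Delta^0_2)$.

\emph{Labels.} Call a finite set $t$ \emph{marked} if $t=\emptyset$, or if $|t|\geq2$, $f(t)=1$ and $f(t^-)=0$. If $t$ is nonempty and marked, then $t^-$ is not marked. Let $\ell(t)$ be the least number of elements that must be deleted from the beginning of $t$ to leave a marked set. Write $i\trianglelefteq j$ if $i=j=0$ or $1\leq i\leq j$. For nonempty $t$, either $\ell(t)=\ell(t^-)+1$ or $\ell(t)=0<\ell(t^-)$. In both cases
\begin{equation}\label{eq:bad}
\ell(t)\ntrianglelefteq\ell(t^-).
\end{equation}
If $t$ is a long enough initial segment of $X$, then $\ell(t)$ is the number $d(X)$ of the previous proof. So $\ell$ is eventually constant. For the rest of this proof, changes and $\rho$ refer to $\ell$. Every singleton is a change, since it has label $1$ and $\ell(\emptyset)=0$.

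\emph{The orders.} Let $\gamma=\omega+\delta_\ell$, and regard $\rho$ as taking values in $\gamma$. Put
$$\eta_i=(\gamma+1)^i,\qquad J_0=(\omega^{\gamma})^*,\qquad J_i=\omega^{\eta_i\cdot\gamma}\quad(i>0).$$
For each nonempty change $t$ we define orders $B_t$ and $\Lambda_t$. The order $B_t$ is a sum of two single points and one copy of $\Lambda_{t'}$ for each change $t'\sqsupset t$. These summands are arranged in order type at most $\omega$ if $\ell(t)>0$, and in the reverse of such an order if $\ell(t)=0$. We set
$$\Lambda_t=B_t\cdot J_{\ell(t)}.$$
Formally, a point of $\Lambda_t$ is a finite sequence recording the successive summands in which it lies, so these orders exist uniformly. The canonical copies of $\Lambda_{t'}$ and $B_{t'}$ inside $\Lambda_t$ are also named by finite sequences. ``Copy'' will always mean one of these.

Thus $\Lambda_t$ is a sum of points and of orders $\Lambda_{t'}$, along an index order $Q_t$. If $\ell(t)=0$, then $Q_t$ is a reversed well-order. If $\ell(t)=j>0$, then $Q_t$ embeds in $\omega\cdot J_j$, which is shorter than $\omega^{\eta_{j+1}}$. It follows that
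\begin{equation}\label{eq:index}
\text{if $i\ntrianglelefteq\ell(t)$, then $\omega^{\eta_i}$ (reversed, if $i=0$) does not embed in $Q_t$.}
\end{equation}
By $\FRA$, there are $m<n$ and an embedding $F:\Lambda_{\{m\}}\to\Lambda_{\{n\}}$.

\emph{Claim.} If $F$ maps a copy of $\Lambda_s$ into a copy of $\Lambda_t$, then there is a change $t'\sqsupseteq t$ with $\ell(s)\trianglelefteq\ell(t')$ such that $F$ maps a copy of $B_s$ into a copy of $\Lambda_{t'}$.

Let $i=\ell(s)$ and $\eta=\eta_i$. When $i=0$, all powers of $\omega$ in this argument are to be reversed. We maintain a change $t'\sqsupseteq t$ and an interval $E\subseteq J_i$ of type $\omega^{\eta\cdot(\rho(t')+1)}$, such that $F$ maps the part $B_s\cdot E$ of the given copy of $\Lambda_s$ into a copy of $\Lambda_{t'}$. We can begin with $t'=t$, because $\rho(t)+1\leq\gamma$. If $i\trianglelefteq\ell(t')$, we are done.

Otherwise, split $E$ into $\omega^\eta$ many consecutive intervals $E_\xi$ of type $\omega^{\eta\cdot\rho(t')}$. Suppose each $B_s\cdot E_\xi$ contained points $y_\xi<z_\xi$ with images in different summands of $\Lambda_{t'}$. Then sending $\xi$ to the index of the summand containing $F(z_\xi)$ would contradict \eqref{eq:index}. So some $B_s\cdot E_\xi$ is mapped into one summand. As $B_s$ has at least two points, that summand is a copy of $\Lambda_{t''}$ for some $t''\sqsupset t'$. Since $\rho(t'')+1\leq\rho(t')$, we may continue with $t''$ and a subinterval of $E_\xi$. The ranks decrease, so the process stops, and the claim is proved.

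\emph{The contradiction.} We construct changes $s_k$ and $t_k\sqsupseteq\{n\}$ such that
$$s_k\sqsubseteq\{m\}\cup t_k,\qquad \ell(s_k)\trianglelefteq\ell(t_k),$$
and $F$ maps a copy of $B_{s_k}$ into a copy of $\Lambda_{t_k}$. Let $s_0=\{m\}$ and obtain $t_0$ from the claim. Given $s_k$ and $t_k$, let $s_{k+1}$ be the longest change which is an initial segment of $\{m\}\cup t_k$. By \eqref{eq:bad},
$$\ell(s_{k+1})=\ell(\{m\}\cup t_k)\ntrianglelefteq\ell(t_k),$$
so $s_{k+1}\sqsupset s_k$. Hence our copy of $B_{s_k}$ contains a copy of $\Lambda_{s_{k+1}}$, and the claim gives $t_{k+1}\sqsupseteq t_k$.

Here and in the claim, each choice is of a finite object satisfying a condition arithmetical in $F$ and $f$. So the sequence $\langle s_k\rangle$ exists. Then $\langle\rho(s_k)\rangle$ is an infinite descending sequence in $\delta_\ell$, a contradiction.
\end{proof}

\section{Limits along tails and well-founded parts}

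We think of a function $G:\N\times[\N]^\omega\to2$ as using $X$ to guess a set. The next lemma finds an $X$ along whose tails the guesses converge at a rate fixed in advance. Put
$$q(v)=6v+3,\qquad G[X]=\{v:G(v,X_{q(v)})=1\}.$$
Because the rate is known, the definition of $G$ will be able to consult its own limit by way of $G[X]$.

\begin{lemma}[$\ACA$]\label{lem:limit}
Assume $\TR(\cC)$. Let $G\in\cC$ and let $P$ be a set. Then there are an infinite set $X$, a set $Y$, and a coded $\omega$-model $\cM$ of $\ACA$ containing $P$ and $Y$, such that
\begin{enumerate}
\item $G(v,X_m)=Y(v)$ whenever $m\geq q(v)$, and hence $G[X_m]=Y$ for all $m$;
\item for every function $h\in\cM$, there is an $m$ with $h(k)\leq x_{m+2^k}$ for all $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first add guesses for finite jumps. Even numbers have level $-1$, and $2\langle n,j\rangle+1$ has level $n$. Let $F(2v,X)=G(v,X)$. For $u=2\langle n,j\rangle+1$, let $F(u,X)=1$ if and only if $j$ enters the jump of
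$$P\oplus\{w: w\text{ has level less than }n\text{ and }F(w,X_{3w+3})=1\}$$
within $x_0$ steps. For each $u$ this recursion is finitely branching and of finite depth, so $F\in\cC$.

Define $e(X)=3u+F(u,X)$ if $u$ is the least number below $x_0$ with $F(u,X)\neq F(u,X_1)$. If there is no such $u$, let $e(X)=3x_0+2$. Then $e(X)\neq e(X_1)$ for every $X$. Apply $\TR(\cC)$ to the truth value of $e(X)<e(X_1)$. For the resulting $X$, the numbers $e(X_m)$ cannot decrease forever. So they increase, and $e(X_m)\geq m$. It follows that $F(u,X_m)$ is constant for $m\geq3u+3$. Call its value $V(u)$, and let $Y(v)=V(2v)$. This gives (1).

Let $V^{<n}$ be the set of elements of $V$ of level less than $n$, and let $u=2\langle n,j\rangle+1$. For every $m$, the oracle in the definition of $F(u,X_m)$ is exactly $P\oplus V^{<n}$. Therefore $u\in V$ if and only if $j\in(P\oplus V^{<n})'$. Moreover, if $j$ enters this jump at all, it does so within $x_{3u+3}$ steps.

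Let $\cM$ consist of the sets computable from some $P\oplus V^{<n}$. It has a code arithmetical in $P\oplus V$, and it is closed under the jump. Given $h\in\cM$, choose $n$ and $i$ such that $\Phi_i^{P\oplus V^{<n}}$ halts on each input $k$, after at least $h(k)$ steps. Then $h(k)\leq x_{3u_k+3}$, where $u_k=2\langle n,\langle i,k\rangle\rangle+1$. Since $u_k$ is a polynomial in $k$, (2) follows.
\end{proof}

To obtain $\LWP$, we guess a jump hierarchy along $L\cdot\alpha$ in the same way. As $L$ may be ill-founded, the recursion need not terminate. But whether it can run forever inside one copy of $L$ is a $\Pi^0_1$ question about $X$, and a $\Delta^0_2$ function may ask that question first. The answers will define the well-founded part.

\begin{proposition}[$\ACA$]\label{prop:lower}
$\TR(\Delta^0_2)$ implies $\LWP$.
\end{proposition}
\begin{proof}
Given $Z$, $L$ and $\alpha$, let $P=Z\oplus L\oplus\alpha$. For $a\in L$, let $D(a,X)$ be the tree of all sequences $(a_0,m_0),\dots,(a_r,m_r)$ which begin with $(a,0)$ and satisfy
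$$a_{i+1}<_La_i,\qquad a_{i+1}\leq x_{m_i},\qquad m_i<m_{i+1}\leq m_i+q(x_{m_i}).$$
This tree is finitely branching, with bounds computable from $X$. So $(P\oplus X)'$ decides whether it is finite. We note three properties.
\begin{itemize}
\item[(a)] $D(a,X)\subseteq D(a,X_1)$.
\item[(b)] If $a<_Lb$ and $D(a,X)$ is infinite, then $D(b,X)$ is infinite.
\item[(c)] If $D(a,X)$ is infinite, then $D(b,X_m)$ is infinite for some $b<_La$ and some $m$.
\end{itemize}

For $a\in L$, let $G(2a,X)=1$ if and only if $D(a,X)$ is finite. For $\lambda=\langle a,\xi\rangle\in L\cdot\alpha$, say that $v=2\langle\lambda,j\rangle+1$ has \emph{level} $\lambda$. For any set $Y$, let $Y^{<\lambda}$ consist of the elements of $Y$ which are even or have level below $\lambda$. For $v$ as above, let $G(v,X)=1$ if and only if
$$D(a,X)\text{ is finite and }j\text{ enters }(P\oplus G[X]^{<\lambda})'\text{ within }x_0\text{ steps}.$$
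All other values of $G$ are $0$.

We check that this recursion terminates for every $X$. A call to $G(v,X_m)$ makes further calls only if $v$ has a level $\langle a,\xi\rangle$ and $D(a,X_m)$ is finite. Those calls are to values $G(v',X_{m+q(v')})$ with $v'<x_m$, where $v'$ is even or of lower level. Suppose there were an infinite chain of calls $G(v_i,X_{m_i})$, with levels $\langle a_i,\xi_i\rangle$. As $\alpha$ is a well-order, $\xi_i$ is constant from some $i_0$ on. Since $a_i\leq v_i$, the pairs $(a_i,m_i-m_{i_0})$ for $i\geq i_0$ form a path through $D(a_{i_0},X_{m_{i_0}})$. But that tree is finite. So by K\"onig's lemma the tree of calls is finite, and $G$ is $\Delta^0_2$.

Take $X$, $Y$ and $\cM$ from Lemma \ref{lem:limit}, and write $Y=I\oplus H$. By (a), an element $a$ of $L$ belongs to $I$ if and only if $D(a,X_m)$ is finite for all $m$. By (b) and (c), $I$ is an initial segment of $L$ and $L\setminus I$ has no least element.

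Suppose that $h\in\cM$ is a descending sequence in $I$. Choose $m$ such that $h(n+1)\leq x_{m+2^n}$ for all $n$. Let $k_0=m+1$ and $k_{n+1}=k_n+q(x_{k_n})$. Since $x_k\geq k$, we have $k_n\geq2^n(m+1)\geq m+2^n$. So the pairs $(h(n),k_n-k_0)$ form a path through $D(h(0),X_{k_0})$, contradicting $h(0)\in I$. Thus $I$ is the well-founded part of $L$ in $\cM$.

Finally, let $\lambda=\langle a,\xi\rangle$ and $v=2\langle\lambda,j\rangle+1$. If $a\notin I$, then $H_\lambda$ is empty. If $a\in I$, then for every $m$ we have $G(v,X_m)=1$ if and only if $j$ enters $(P\oplus Y^{<\lambda})'$ within $x_m$ steps. Letting $m$ grow, we get $H_\lambda=(P\oplus I\oplus H_{<\lambda})'$. So $H\in\cM$ is a jump hierarchy over $P\oplus I$ along $I\cdot\alpha$.
\end{proof}

\section{Results}

For the converse we need a $\beta$-model whose ordinals are bounded by $I$. The next lemma is a form of the Gandy basis theorem; compare \cite[Lemma VII.2.9]{sosa}. Using a leftmost path to make many $\Sigma^1_1$ decisions at once is due to Marcone \cite{Marcone}.

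\begin{lemma}[$\ACA$]\label{lem:beta}
For every $Z$ there is a $Z$-computable linear order $L_Z$ with the following property. If $L_Z$ has a well-founded part $I$, then there is a coded $\beta$-model $\cN$ containing $Z$ such that every well-order in $\cN$ embeds in $I$. The model and the embeddings are arithmetical in $Z\oplus I$, uniformly in $Z$ and in the index of the well-order.
\end{lemma}
\begin{proof}
For $g\in\N^\N$, write $g_j(n)=g(\langle j,n\rangle)$. Fix a computable list $(e_j,k_j)$ of all pairs of numbers, with $k_j\leq j$. Let $S_j^g$ be the tree $T_{e_j}^A$ for $A=Z\oplus g_0\oplus\dots\oplus g_{k_j-1}$. Consider the following $\Pi^0_1$ condition on $g$:
\begin{center}
for every $j$, if $g_j(0)=0$ then $n\mapsto g_j(n+1)$ is a path through $S_j^g$.
\end{center}
Let $T$ be the $Z$-computable tree of strings whose entries do not yet witness a failure of this condition. Let $L_Z=\KB(T)$. The constant function $1$ is a path through $T$, so the root is not in $I$.

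We define a path $g$ such that $g\uhr n\notin I$ and all nodes to the left of $g\uhr n$ are in $I$. Since $g\uhr n$ is not least in $L_Z\setminus I$, some proper extension of it is outside $I$. Hence so is some child. Let $g\uhr(n+1)$ be the leftmost such child. Let $\cN$ consist of the sets computable from $Z$ and finitely many $g_j$.

If $g_j(0)=0$, then $S_j^g$ has a path in $\cN$. Suppose $g_j(0)\neq0$. Send $\sigma\in S_j^g$ to the string of length $\langle j,|\sigma|+1\rangle$ which agrees with $g$ on the columns before $j$, has $0$ followed by $\sigma$ in column $j$, and has only $1$s in later columns. This string is in $T$. It first differs from $g$ at $\langle j,0\rangle$, where it lies to the left, so it is in $I$. The map preserves proper extension and the left-to-right order. So it embeds $\KB(S_j^g)$ in $I$.

Every tree in $\cN$ is contained in some $S_j^g$ with the same paths. So either it has a path in $\cN$, or its Kleene--Brouwer order embeds in $I$ and it is well-founded. By the Kleene normal form theorem, $\cN$ is a $\beta$-model. A well-order in $\cN$ embeds in the Kleene--Brouwer order of its tree of descending sequences, and hence in $I$. Choosing least indices makes everything uniformly arithmetical.
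\end{proof}

\begin{proposition}[$\ACA$]\label{prop:upper}
Assume $\LWP$. If $f:[\N]^{<\omega}\to k$ is eventually constant, then $\bar f$ is constant on the cofinite subsets of some infinite set.
\end{proposition}
\begin{proof}
Apply $\LWP$ to $f$, $L_f$ and $1+\delta_f$, obtaining $\cM$ and $I$. We work inside $\cM$. Let $\cN$ be given by Lemma \ref{lem:beta}.

Say that an infinite set $Y$ lying above a change $s$ \emph{keeps} $s$ if $f(s\cup t)=f(s)$ for every finite initial segment $t$ of $Y$. This is a closed condition. Going through the changes in order of their codes, use the open Ramsey theorem in $\cN$ to choose a decreasing sequence of infinite sets $Y_s\in\cN$, with $Y_s$ above $s$ and homogeneous for keeping $s$. By taking least indices, we make the sequence arithmetical in $\cN$.

Call $s$ \emph{stable} if all infinite subsets of $Y_s$ keep $s$, and in that case let $R_s=\{\emptyset\}$. Otherwise, let
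$$R_s=\{t\in[Y_s]^{<\omega}:f(s\cup t')=f(s)\text{ for all }t'\sqsubseteq t\}.$$
Each $R_s$ is a well-founded tree in $\cN$. Let $K$ be the set of pairs $(s,t)$ with $t\in R_s$, ordered first by $\rho(s)$ and then by $\KB(R_s)$. Both $\omega$ and the orders $\omega\cdot\KB(R_s)$ embed in $I$, uniformly. So $\omega\cdot(1+K)$ embeds in $I\cdot(1+\delta_f)$, arithmetically in $f\oplus I$. By Lemma \ref{lem:recursion}, we may carry out arithmetical recursion along the well-order $K$.

We use it to define colors $w(s,t)<k$ and sets $C(s,t)\subseteq Y_s$. At any stage, call a set \emph{large} if it has infinite intersection with every finite intersection of sets $Y_{s'}$ and previously defined sets $C(s',t')$. If $s$ is stable, let $w(s,\emptyset)=f(s)$ and $C(s,\emptyset)=Y_s$. Otherwise, for $y\in Y_s$ above $t$, define
$$(s,t)*y=\begin{cases}(s,t\cup\{y\})&\text{if }t\cup\{y\}\in R_s,\\ (s\cup t\cup\{y\},\emptyset)&\text{otherwise.}\end{cases}$$
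In the second case $s\cup t\cup\{y\}$ is a change properly extending $s$. So in both cases $(s,t)*y$ is below $(s,t)$ in $K$. Let $w(s,t)$ be the least $i<k$ for which
$$\{y\in Y_s: y\text{ is above }t\text{ and }w((s,t)*y)=i\}$$
is large, and let $C(s,t)$ be that set. By arithmetical transfinite induction, all finite intersections of the sets $Y_{s'}$ and $C(s',t')$ are infinite, and so such an $i$ always exists.

Choose $X=\{x_0<x_1<\cdots\}$ so that $x_r\in C(s,t)$ for each of the finitely many $(s,t)\in K$ with $s\cup t\subseteq\{x_0,\dots,x_{r-1}\}$. Let $X'$ be an infinite subset of $X$. Start at $(\emptyset,\emptyset)$, and as long as the current pair $(s,t)$ has $s$ unstable, move to $(s,t)*y$, where $y$ is the next element of $X'$ after $s\cup t$. Since $y\in C(s,t)$, this move does not alter $w$. The pairs descend in $K$, so we reach a pair $(s,\emptyset)$ with $s$ stable. The rest of $X'$ lies in $C(s,\emptyset)=Y_s$, and therefore
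$$\bar f(X')=f(s)=w(s,\emptyset)=w(\emptyset,\emptyset).$$

We have shown this for all infinite $X'\subseteq X$ in $\cM$. These include the cofinite subsets of $X$, and the value of $\bar f$ is arithmetical and hence absolute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each of (1) and (3) implies $\TR(\Delta^0_2)$, by Propositions \ref{prop:fra} and \ref{prop:three}. So each implies (2), by Proposition \ref{prop:lower}. Proposition \ref{prop:upper} shows that (2) implies (4), which clearly implies (3). Finally, (2) implies $\ATR$, as one sees by taking $L$ to be a single point. So (2) implies (1) by Theorem \ref{thm:montalban}.
\end{proof}

We now compare $\LWP$ with its neighbors. The principle $\TLPP$ says that for every ill-founded tree $T$ and well-order $\alpha$, there is a path $g$ through $T$ such that the $\alpha$th jump of $T\oplus g$ exists and computes no path to the left of $g$. By \cite[Proposition 2.1]{Freund24}, $\PCAG$ is equivalent to the statement that for every $Z$ there are coded $\omega$-models $\cN\in\cM$ such that $Z\in\cN$ and
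$$\cM\models\ATR+\text{``$\cN$ is a $\beta$-model.''}$$

\begin{proposition}[$\ACA$]\label{prop:tlpp}
$\LWP$ implies that every set belongs to a coded $\omega$-model of $\ACA+\TLPP$.
\end{proposition}
\begin{proof}
Given $Z$, apply $\LWP$ to $Z$, $L_Z$ and the well-order $1$. This gives $\cM$ and $I$, and Lemma \ref{lem:beta} gives a $\beta$-model $\cN$ inside $\cM$. Suppose that in $\cN$, $T$ is an ill-founded tree and $\alpha$ is a well-order. In $\cM$, the set of nodes of $T$ that lie on a path is arithmetical in $\cN$, and hence so is the leftmost path $g$. The order $\omega\cdot(1+\alpha)$ belongs to $\cN$, so it embeds in $I$. By Lemma \ref{lem:recursion}, the $\alpha$th jump of $T\oplus g$ exists in $\cM$. Thus $\cM$ satisfies the conclusion of $\TLPP$ for $T$ and $\alpha$. That conclusion is $\Sigma^1_1$, so it holds in $\cN$.
\end{proof}

Let $\QWP$ be the quadratic variant of $\LWP$, in which $I\cdot\alpha$ is replaced by $I\cdot I$.

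\begin{proposition}[$\ACA$]\label{prop:quadratic}
$\PCAG$ implies $\QWP$, and $\QWP$ implies that every set belongs to a coded $\omega$-model of $\ACA+\LWP$.
\end{proposition}
\begin{proof}
If $L$ belongs to a coded $\beta$-model $\cN$, then its well-founded part exists and is arithmetical in $\cN$. It is the set of points below which $\cN$ has no descending sequence. So a model $\cM$ given by $\PCAG$ contains the well-founded part $I$ of the given order, and by $\ATR$ it contains a jump hierarchy along $I\cdot I$.

Now apply $\QWP$ to $Z$ and $L_Z$, obtaining $\cM$, $I$ and, by Lemma \ref{lem:beta}, $\cN$. Let $Z_1,L,\alpha$ be an instance of $\LWP$ in $\cN$, and work in $\cM$. Let $I_1$ be the well-founded part of $L$. Enumerate $I_1$ and cut it at each new maximum. This splits $I_1$ into at most $\omega$ consecutive intervals, each of which is a well-order in $\cN$. Hence $\omega\cdot I_1$ embeds in $I\cdot\omega$.

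Put $K=I_1\cdot\alpha+\omega$. Then $\omega\cdot(1+K)$ embeds in $I\cdot(1+\omega\cdot\alpha+1)$. This in turn embeds in $I\cdot I$, because $1+\omega\cdot\alpha+1$ is a well-order in $\cN$. All these maps are arithmetical in $Z\oplus I$. By Lemma \ref{lem:recursion}, there is a jump hierarchy over $Z_1\oplus L\oplus\alpha\oplus I_1$ along $K$. The sets computable from one of its columns form a coded $\omega$-model as required by $\LWP$. The existence of such a model is $\Sigma^1_1$, so it holds in $\cN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
The first sentence follows from Theorem \ref{thm:main} and Propositions \ref{prop:tlpp} and \ref{prop:quadratic}. A $\Pi^1_2$ sentence is true if every set belongs to an $\omega$-model of it, so we get the two implications. They are strict by G\"odel's second incompleteness theorem.
\end{proof}

\section{Borel colorings require iterated hyperjumps}

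In this section we prove Theorem \ref{thm:borel}. It is clear that (2) implies (1). The next two propositions give the remaining implications.

\begin{proposition}[$\ACA$]
If the shift graph has no completely determined Borel $3$-coloring, then statement \textup{(3)} of Theorem \ref{thm:borel} holds.
\end{proposition}
\begin{proof}
Every $\Delta^0_2$ set has a completely determined code. So $\LWP$ holds by Theorem \ref{thm:main}, and hence so does $\ATR$. By Proposition \ref{prop:three}, we have $\TR(\cC)$ for the class of Borel functions.

Given $Z$ and $\alpha$, let $P=Z\oplus\alpha$. For $\xi\in\alpha$ and $v=\langle\xi,\langle e,\sigma\rangle\rangle$, let $G(v,X)=1$ if and only if
$$T_e^{P\oplus G[X]_{<\xi}}\text{ has no path $h$ extending $\sigma$ with $h(n)\leq x_{2^n}$ for all $n$.}$$
Let $G$ be $0$ elsewhere. By K\"onig's lemma, the displayed condition is arithmetical in $P$, $X$ and $G[X]_{<\xi}$. So the values of $G$ on all tails of $X$ are given by one arithmetical recursion along $\alpha$, and $G$ is Borel.

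Take $X$, $Y$ and $\cM$ from Lemma \ref{lem:limit}. Fix $\xi$ and $e$, and let $T=T_e^{P\oplus Y_{<\xi}}$. Since $G[X_m]=Y$ for all $m$, and the bounds increase with $m$, we have $\langle e,\sigma\rangle\notin Y_\xi$ if and only if, for some $m$, the tree $T$ has a path extending $\sigma$ and bounded by $n\mapsto x_{m+2^n}$.

Every path in $\cM$ has such a bound. So if $\langle e,\sigma\rangle\in Y_\xi$, then no path through $T$ in $\cM$ extends $\sigma$. If $\langle e,\sigma\rangle\notin Y_\xi$, then $\sigma\in T$ and $\langle e,\tau\rangle\notin Y_\xi$ for some child $\tau$ of $\sigma$. Iterating this, $Y$ computes a path extending $\sigma$. Thus $\cM$ satisfies $Y_\xi=\HJ(P\oplus Y_{<\xi})$ for all $\xi$.
\end{proof}

For the converse we attach an approximation to every node of a Borel code, and read evaluation maps off these approximations. Measure decompositions play the same role in \cite{Westrick}.

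\begin{proposition}[$\ACA$]
Statement \textup{(3)} of Theorem \ref{thm:borel} implies that the shift graph has no completely determined Borel coloring with finitely many colors.
\end{proposition}
\begin{proof}
Given codes for the color classes, join them under a new root to form one code $T$. Let $\cM$ contain $T$ and a hyperjump hierarchy, in its sense, over $T$ along $\omega\cdot\KB(T)$.

By recursion along $\KB(T)$, we define infinite sets $Y_\sigma$ and functions $w_\sigma:[\N]^{<\omega}\to2$. A \emph{$\sigma$-stem} of $X$ is a nonempty finite initial segment $s$ of $X$ such that $\max s\in Y_\sigma$ and $X\setminus s\subseteq Y_\sigma$. We ensure that $Y_\sigma\subseteq^*Y_\tau$ for all $\tau<\sigma$, and that for every infinite $X\in\cM$ with $X\subseteq^*Y_\sigma$:
\begin{itemize}
\item[(i)] $w_\sigma$ has the same value $E_\sigma(X)$ on all $\sigma$-stems of $X$;
\item[(ii)] the values $E_\tau(X)$ satisfy the condition at $\sigma$ for being an evaluation map.
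\end{itemize}

Suppose $\sigma$ is a union node. The earlier sets form a $\subseteq^*$-chain. So we can arithmetically choose $Y=\{y_0<y_1<\cdots\}$ almost contained in all of them, with $y_r\in Y_{\sigma i}$ for each child $\sigma i$ with $i\leq r$. For finite $s$, let $U_s$ be the open set of those infinite $X'\subseteq Y$ above $s$ which have an initial segment $t$ such that, for some $r$ and some child $\sigma i$ with $i\leq r$,
$$\max t=y_r\quad\text{and}\quad w_{\sigma i}(s\cup t)=1.$$
Whenever $\max t=y_r$ and $i\leq r$, the set $s\cup t$ is a $\sigma i$-stem of $s\cup X'$. So for such $X'$ in $\cM$, we have $X'\in U_s$ if and only if $E_{\sigma i}(s\cup X')=1$ for some $i$.

Inside $\cM$, take a coded $\beta$-model containing $Y$ and the earlier data. Choose infinite sets $Y=Y^0\supseteq Y^1\supseteq\cdots$ in it, where $Y^{r+1}$ lies above $z_r=\min Y^r$ and is homogeneous for all $U_s$ with $\max s=z_r$. Let $Y_\sigma=\{z_r:r\in\N\}$. For $\max s=z_r$, let $w_\sigma(s)=1$ if and only if $Y^{r+1}\in U_s$, and let $w_\sigma$ be $0$ elsewhere. Then (i) and (ii) hold. At an intersection node, exchange $0$ and $1$. At a leaf, let $U_s$ consist of those $X'$ for which $s\cup X'$ is in the given clopen set.

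The hyperjump of $A$ computes the well-founded part of $L_A$. So by Lemma \ref{lem:beta}, each step is uniformly computable from a fixed finite number of hyperjumps of the earlier data. By effective transfinite recursion, the whole construction is computable from the hierarchy and belongs to $\cM$. The inductive conditions are arithmetical in the code of $\cM$, so arithmetical transfinite induction suffices to verify them.

Let $\tau_0,\dots,\tau_{k-1}$ be the children of the root $\langle\rangle$. Choose an infinite $X\in\cM$, contained in $Y_{\langle\rangle}$ and in every $Y_{\tau_j}$, on which each function $y\mapsto w_{\tau_j}(\{y\})$ is constant. By (ii), $\sigma\mapsto E_\sigma(X_m)$ is an evaluation map for $X_m$, and its value at $\tau_j$ is $w_{\tau_j}(\{x_m\})$. So $X$ and $X_1$ have the same color.
\end{proof}

\begin{corollary}
$\PCA$ does not prove that the shift graph has no Borel $3$-coloring.
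\end{corollary}
\begin{proof}
Take $\alpha=\omega$ in Theorem \ref{thm:borel}(3). The sets computable from one of the columns of the hierarchy form a submodel closed under the hyperjump of $\cM$. This is a $\beta$-submodel of $\cM$, and it satisfies $\PCA$. So the statement implies the consistency of $\PCA$.
\end{proof}

\end{document}
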